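# Finitely based well-quasi-ordered permutation classes have algebraic generating functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a permutation class with a finite basis and no infinite antichain has an algebraic generating function, and that an unambiguous specification of the class can be computed from its basis. This extends the theorem of Albert and Atkinson on classes with finitely many simple permutations. It also settles the finitely based case of a conjecture of Vatter, which is false for arbitrary classes. The main step is to show that these classes have bounded tree-width. The proof rests on a generalization of pin sequences, from which we build infinite antichains.

*Keywords:* permutation class; finite basis; well-quasi-order; algebraic generating function; tree-width; pin sequence.

## 1. Introduction

A recurring goal in the study of permutation patterns is to find conditions under which a class has enough structure to be enumerated, and then to extract that structure by an algorithm. The model result is due to Albert and Atkinson [AA]: a class with finitely many simple permutations is finitely based, is well-quasi-ordered (wqo), and has an algebraic generating function. Brignall, Ruškuc and Vatter [BRV] showed that its hypothesis is decidable from the basis. Bassino, Bouvel, Pierrot and Rossin [BBPR] gave an efficient test, and proposed to go on and compute the structure of the class. This was done in [BBPPR].

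Having finitely many simple permutations is a strong restriction, and algebraicity has since been established for several other families. Examples are geometric grid classes [AABRV], their inflations [ARV], and the wqo subclasses of $Av(321)$ [ABRV]. Vatter [V] conjectured the common explanation: a class is wqo if and only if all its subclasses have algebraic generating functions. Brignall and Vatter [BV] disproved this by constructing uncountably many wqo classes with distinct enumerations. Such a counting argument says nothing about finitely based classes, which are those an algorithm can take as input. A finite basis alone does not even force D-finiteness [GP, Z].

We show that the two hypotheses together suffice.

**Theorem 1.1.** *Every finitely based wqo permutation class has bounded tree-width.*

**Theorem 1.2.** *Every finitely based wqo permutation class has an algebraic generating function. An algorithm computes an unambiguous context-free specification of the class from its basis.*

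**Corollary 1.3.** *A finitely based class is wqo if and only if all its subclasses have algebraic generating functions.*

Theorem 1.1 is the analogue for permutations of a conjecture of Lozin, Razgon and Zamaraev [LRZ] on finitely defined classes of graphs. The closest result is that of Duron, Mählmann and Toruńczyk [DMT], who bound the clique-width of hereditary graph classes that remain wqo when vertices carry two labels. Labels are not available to us, because a finitely based wqo class need not be wqo with labels [BEV].

> **Structure of the proof.**
> 1. A finitely based wqo class of unbounded tree-width contains arbitrarily long *thick paths*.
> 2. A finitely based class with arbitrarily long thick paths contains arbitrarily long *chains* in a fixed frame.
> 3. Long chains whose points can be doubled yield an infinite antichain.
> 4. A finitely based class of bounded tree-width is in bijection with a regular language of trees.

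Section 2 sets up the definitions. Section 3 builds antichains from chains, and Section 4 proves Theorem 1.1. The second step above is the most technical, and its proof occupies the appendices. Section 5 gives the algorithm, and Section 6 concludes.

## 2. Preliminaries on permutations

### 2.1. Classes and tree-width

We identify a permutation with any set of points isomorphic to its diagram. An infinite set of points *belongs to* a class if all its finite subsets do.

Throughout, $\mathcal C=Av(B)$ with $B$ finite and nonempty, and $k\ge4$ bounds the sizes of the elements of $B$. Membership in $\mathcal C$ is therefore decided by subsets of at most $k$ points. If $\mathcal C$ is wqo, then each of its subclasses is finitely based, since the minimal members of $\mathcal C$ outside the subclass form an antichain.

The graph $G_\pi$ joins two points of $\pi$ when they are consecutive in position or in value [AR]. The *tree-width* of $\pi$ is that of $G_\pi$. We write $\operatorname{cut}(A)$ for the number of edges leaving a set $A$ of points. A set $W$ of points is *linked* if $\operatorname{cut}(A)\ge\min(|W\cap A|,|W\setminus A|)$ for every $A$. The next lemma is standard.

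**Lemma 2.1.** *If $\pi$ has no linked set of size $w$, its tree-width is $O(w)$.*

*Proof.* We split $\pi$ recursively, keeping $\operatorname{cut}(S)\le4w$ for every part $S$. If fewer than $w$ points of $S$ have a neighbour outside $S$, we split off any single point. Otherwise let $W$ consist of $w$ such points, and let $A$ witness that $W$ is not linked. Then
$$\operatorname{cut}(S\cap A)\le\operatorname{cut}(S)-|W\setminus A|+\operatorname{cut}(A)<\operatorname{cut}(S),$$
and likewise for $S\setminus A$. We split $S$ into these two nonempty parts. The resulting binary tree gives a tree decomposition of width $O(w)$. ∎

### 2.2. Frames and chains

A *frame* is a finite family of disjoint oriented intervals of the two axes, called *strips*. Within a strip, the words "before" and "precedes" refer to its orientation. A set of points is *gridded* if both coordinates of each point lie in strips. These two strips form the *cell* of the point, and we view cells as edges of a bipartite graph on the strips.

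We write $p\to q$ if $q$ precedes $p$ in a strip that they share. The *sum* $\sigma\boxplus\tau$ places $\sigma$ before $\tau$ in every strip. A finite gridded set is the sum of its strongly connected components, taken in a suitable order. For monotone grid classes, these notions appear in [BBR].

**Definition 2.2.** Let $w=s_0s_1\cdots s_n$ be a walk on strips that alternates between the axes. Its *chain* $\operatorname{Ch}(w)$ has points $p_1,\dots,p_n$, with $p_i$ in the cell $s_{i-1}s_i$. In each strip the coordinates are ordered by the time of the visit. At the visit $s_i$, the point $p_{i+1}$ precedes $p_i$.

Proper pin sequences are chains for the four half-axes oriented outwards, and pin words [BRV, BBPR] encode their walks. Chains that wind round a cycle underlie the antichains of [MV].

**Lemma 2.3.**
1. *A shortest directed path with at least three points is a chain.*
2. *A subset of $\operatorname{Ch}(w)$ is a sum of chains of factors of $w$.*
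3. *If $w$ is the concatenation of walks $w'$ and $w''$ that share only their junction, and each visits it once, then $\operatorname{Ch}(w)=\operatorname{Ch}(w'')\boxplus\operatorname{Ch}(w')$.*
4. *Suppose that the cells of a finite gridded set form a forest, and that the two strips of each cell order its points in the same way. Then the set is a sum of single points.*

*Proof.* In a shortest path, $p_i$ precedes $p_j$ in every common strip when $j\ge i+2$. Two consecutive arcs cannot come from the same strip, and no arc comes from two strips, since either would give a shortcut. This proves (1). Statements (2) and (3) follow from the definition.

For (4), consider a shortest directed cycle. If it has two points, they lie in one cell whose strips order them differently. Otherwise each strip contains at most two of its points, and these are consecutive, so its cells form a cycle. ∎

### 2.3. Thick paths

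Let $G$ be a bipartite graph on the strips of a frame. *Strands over $G$* consist of a countable set of points in each edge of $G$, with the following properties. The points have distinct *parameters* in $(0,1)\setminus\{1/2\}$, the parameters in each edge are dense, and each strip orders its coordinates by increasing parameter. The finite subsets of the strands are exactly the sums of single points over $G$.

A *thick path* is a set of strands over a path. Restricting its parameters to an interval gives another thick path. Containing thick paths of every length is the long path property of [JOP].

**Remark 2.4.** Suppose that each strip of $G$ lies inside a strip of another frame, with either orientation. For the relation $\to$ of that frame, we can follow any walk of $G$ by a directed path of strand points whose parameter changes as little as we like. Indeed, at each step we choose a slightly smaller or slightly larger parameter, as the orientation requires. We call this *moving along the strands*.

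## 3. Chains in well-quasi-ordered classes

In this section $\mathcal C$ is wqo. Our aim is to show that a long chain in $\mathcal C$ has very few other points near it.

**Definition 3.1.** A *marked chain* is a chain together with further gridded points, called *markers*. Every point has an index, that of $p_i$ being $i$. Two points whose indices differ by at least $2$ appear in the order of their indices in every common strip. An interval of indices is *marked* if it contains the indices of a marker and of a chain point that share a strip.

**Lemma 3.2.** *For each frame, the number of disjoint marked intervals in a marked chain belonging to $\mathcal C$ is bounded.*

*Proof.* Suppose not, and let $t$ be the number of strips.

*A periodic marked chain.* Keep one suitable marker in every other marked interval. The marked chain is then described by a word over a finite alphabet. Its $i$-th letter records $s_{i-1}$ and $s_i$ and, if there is a marker of index $i$, its cell and its position relative to $p_{i-1},p_i,p_{i+1}$. Any set of at most $k$ points is a sum of at most $k$ pieces, each determined by a factor of length $k+2$.

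By Ramsey's theorem, some such word has consecutive factors $u_1,\dots,u_{2k}$ with the following properties. Each is longer than $k+2$ and contains a marked interval. All begin with the same $k+2$ letters. The set of factors of length $k+2$ that start in $u_a$ does not depend on $a$.

Every factor of length $k+2$ of $u_1u_1u_1\cdots$ then starts in each $u_a$. So any $k$ points of the marked chain described by this periodic word can be realized with their pieces in $u_1,u_3,u_5,\dots$. Hence this periodic marked chain belongs to $\mathcal C$.

Fix in each period one marker that shares a strip with the chain. Let $\sigma_d$ consist of $nd$ periods of the chain and the marker of every $d$-th period, where $n$ is large in terms of $t$. We show that $\sigma_d\not\le\sigma_{d'}$ whenever $d'>|\sigma_d|+3$. This contradicts wqo.

*There is no embedding.* Let $f$ embed $\sigma_d$ in $\sigma_{d'}$. The strips of $\sigma_{d'}$ have $2t$ ends. So the chain of $\sigma_d$ has a portion $I$, spanning as many markers as we like, whose coordinates in any one strip are all sent into a single strip. Let $X=f(I)$. Let $J$ be $I$ without its first and last $10(t+1)$ periods. Call an index of $\sigma_{d'}$ a *gap* if no point of $X$ has that index.

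We claim that no gap separates two points of $f(J)$. Given a gap, colour each point of $I$ according to whether its image comes before or after the gap. The gap splits $X$ as a sum, so the colour changes at most once along each strip of $I$.

Near each end of $I$ there are therefore two consecutive periods in which no strip changes colour. Each such pair of periods is monochromatic, since consecutive chain points share a strip. If the two ends have the same colour, then $J$ is monochromatic. Otherwise the colour of the first end forms an initial segment of every strip. Since $p_{i+1}$ precedes $p_i$ in some strip, this colour then propagates along all of $I$, which is absurd. The claim follows.

So $f(J)$ lies in an interval $[a,b]$ of indices containing no gap. This interval has at most $|X|$ elements, so at most one marker has its index in $[a-1,b+1]$. Thus at most four points with index in $[a-1,b+1]$ lie outside $X$.

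Now take a marker of $\sigma_d$ with two periods of $J$ on each side of it. It lies between two points of $J$ in some strip. Its image therefore has index in $[a-1,b+1]$, and is not in $X$. For large $n$ there are five such markers, a contradiction. ∎

Given a subset $Z$ of a gridded set, the *rank* of a point is its directed distance from $Z$, possibly infinite. Points whose ranks differ by at least $2$ appear in the order of their ranks in every common strip.

**Lemma 3.3.** *For each frame with $t$ strips there is $L$ with the following property. For every gridded member of $\mathcal C$ and every $Z$, there is $i<L$ such that at most $t$ points have rank $i$ and at most $t$ points have rank $i+1$.*

*Proof.* We use induction on $t$. We may assume that some point has very large finite rank. Take a shortest path to it, which is a chain. By Ramsey's theorem there are many consecutive intervals of ranks in each of which the chain meets the same set $S$ of strips.

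By Lemma 3.2, only boundedly many of these intervals contain the rank of a point off the chain with a coordinate in $S$. So there is a long range of ranks in which all points off the chain avoid $S$. Each of these points, except in the first rank of the range, is reached from a point of the previous rank. That point shares a strip with it, so it is also off the chain.

We may therefore apply the induction hypothesis to these points, in the frame without $S$. Adding back the chain adds one point to each rank. ∎

Let $\mathcal C^{(2)}$ be the class of permutations from which a member of $\mathcal C$ can be obtained by replacing every point by $12$ or $21$.

**Corollary 3.4.** *The class $\mathcal C^{(2)}$ is finitely based and contains every thick path that belongs to $\mathcal C$. For each frame, the chains in $\mathcal C^{(2)}$ have bounded length.*

*Proof.* It is a subclass of $\mathcal C$, hence finitely based. Strand points can be doubled by density. In a doubled chain, the second copy of $p_i$ is a marker of index $i$, so Lemma 3.2 applies. ∎

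## 4. Tree-width of well-quasi-ordered classes

We first find, near any large set of points, a region in which the permutation is homogeneous. This part does not use wqo.

### 4.1. Zones

Let $\Pi$ belong to $\mathcal C$ and be gridded in a frame whose strips we call *atoms*. Suppose that each atom lies in at most $k$ nonempty cells. For an ordinary permutation, every coordinate is an atom. Let $W$ be a set of atoms of the horizontal axis.

**Definition 4.1.** Consider a frame with a distinguished strip, the *root*. Divide each strip into *layers* $1,\dots,N$ along its orientation, so that each atom lies in one layer or misses the strips. The *content* is the set of points of $\Pi$ with both coordinates in strips, and $H$ is the graph of its cells. This is a *zone of radius $\rho$* if:

- **(Z1)** every layer of the root contains an atom of $W$, and every strip is within distance $\rho$ of the root in $H$;
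- **(Z2)** for each $i$, every gridded pattern of size at most $k$ of the content occurs with all its coordinates in layer $i$;
- **(Z3)** if a point has a coordinate in layer $i$, with $1<i<N$, of a strip at distance less than $\rho$ from the root, then its other coordinate is in layer $i-1$, $i$ or $i+1$ of a strip.

**Lemma 4.2.** *For all $\rho$ and $N\ge k$, a zone exists whenever $|W|$ is large enough in terms of $k,\rho,N$. Its graph has maximum degree less than $k$.*

*Given a path $P$ in the graph of atoms, we may also require two things. The ends of $P$ lie outside the strips. Any triple of strips visited by three consecutive atoms of $P$ is visited in this way within every layer.*

*Proof.* Consider a sequence of counterexamples with $|W|\to\infty$. Call a rooted graph on a frame *feasible* if it can be realized in members of the sequence, with arbitrarily many layers, so that (Z1) holds and each edge has a point in each layer. A single strip is feasible.

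A strip with $k$ neighbours would give every permutation of size $k$, by choosing a suitable layer for each neighbour. So feasible graphs have degree less than $k$, and hence bounded size. Choose one with the most edges.

Write $U[a,d)$ for the union of the layers $a,\dots,d-1$. Colour $a<b<c<d$ red if some point has one coordinate in $U[b,c)$, in a strip at distance less than $\rho$ from the root, and its other coordinate outside $U[a,d)$.

Suppose that there are arbitrarily large red homogeneous sets. Let $a$ and $d$ be the extreme elements of such a set. We obtain many of these points, in different layers. By the pigeonhole principle and the Erdős–Szekeres theorem, many of them start in the same strip and end monotonically in distinct atoms of one component of the complement of $U[a,d)$. After merging layers, these atoms form a new pendant strip. This contradicts maximality.

So there are large homogeneous sets with no red quadruple. Merging layers along such a set gives (Z3). Next apply Ramsey's theorem to pairs $b<c$, coloured by the patterns and the triples of $P$ that occur in $U[b,c)$. Merging layers again gives (Z2) and the condition on triples.

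By maximality, the content has no cell outside the chosen graph. Finally, restrict to a range of $N$ layers that avoids the ends of $P$. ∎

Given a zone, let $\mathcal D$ be the set of gridded permutations whose patterns of size at most $k$ all occur in the content. Then $\mathcal D\subseteq\mathcal C$. By (Z2), $\mathcal D$ is closed under $\boxplus$. In particular, strands over $H$ belong to $\mathcal C$.

### 4.2. Thick paths are the only obstruction

**Proposition 4.3.** *If $\mathcal C$ is wqo and has unbounded tree-width, it contains thick paths of every length.*

*Proof.* Fix $\rho$. By Lemmas 2.1 and 4.2, some $\pi\in\mathcal C$ has a zone of radius $\rho$ whose root layers all meet a linked set $W$. We take $N$ very large. If some strip is at distance $\rho$ from the root, then $H$ contains a path of length $\rho$, and we are done.

Otherwise (Z3) applies to all strips. Let $t$ be their number, and consider the points with a coordinate in layers $2,\dots,N-1$. Each has its coordinates in equal or adjacent layers. Define ranks from the points with a coordinate in a layer at most $a$. Take $L$ and $i$ from Lemma 3.3, and let $Z_a$ be the set of points of rank at most $i$.

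Each arc raises the higher layer of a point by at most one, so $Z_a$ stays within the layers up to $a+L+1$. After deleting the at most $2t$ points of ranks $i$ and $i+1$, the set $Z_a$ is an initial segment of every strip.

Hence $A=Z_{\lfloor3N/4\rfloor}\setminus Z_{\lfloor N/4\rfloor}$ has $\operatorname{cut}(A)=O(t^2)$. But $A$ and its complement each contain at least $N/5$ points of $W$. For large $N$, this contradicts the fact that $W$ is linked. ∎

The following result is proved in the appendices.

**Theorem 4.4.** *Let $\mathcal C$ be finitely based. If for each frame the chains in $\mathcal C$ have bounded length, then the thick paths in $\mathcal C$ have bounded length.*

Here is an outline of its proof. A long thick path passes many times through a zone of its own. Somewhere these passages must be entangled, for otherwise the finite basis would let us reconnect them into a cycle (Appendix A). From this we derive a new, coarser thick path that is followed by an everywhere entangled passage (Appendix B). Iterating the construction gives nested paths, which contain a long chain running from the finest scale to the coarsest (Appendix C).

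*Proof of Theorem 1.1.* By Corollary 3.4, Theorem 4.4 applies to $\mathcal C^{(2)}$. So the thick paths in $\mathcal C^{(2)}$, and hence those in $\mathcal C$, have bounded length. Proposition 4.3 concludes the proof. ∎

## 5. An algorithm computing the generating function

We now encode the class by trees, using monadic second-order logic (MSO) on permutations viewed as sets with two linear orders. Braunfeld [Bra] used MSO in a similar spirit for geometric grid classes.

We use three standard facts, for which see [CE]:

- MSO properties of the output of an MSO transduction translate back to its input.
- MSO-definable sets of labelled trees are effectively regular.
- MSO satisfiability is decidable on structures of bounded tree-width.

We also need the following result.

**Theorem 5.1** (Bojańczyk and Pilipczuk [BP1, BP2]). *For each $w$ there is an MSO transduction from graphs to tree decompositions such that every output is a decomposition of the input of width at most $w$, and every graph of tree-width at most $w$ has an output.*

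**Proposition 5.2.** *The members of $\mathcal C$ of tree-width at most $w$ are in size-preserving bijection with a regular language of labelled plane trees. An automaton for this language is computable from $B$ and $w$.*

*Proof.* Call a rooted tree on the points of $\pi$ *good* if every edge of $G_\pi$ joins a point to one of its ancestors, and every subtree has at most $w$ neighbours outside it. A good tree gives a decomposition of width at most $w$. Conversely, from such a decomposition we get a good tree by placing each point at its highest bag, with ties broken from left to right.

By Theorem 5.1 there is therefore an MSO formula $\varphi_w$, with set parameters, that defines a good tree for some choice of parameters exactly when $\pi$ has tree-width at most $w$. We can find $\varphi_w$ by enumerating formulas, since this property of a formula is decidable.

The lexicographically least successful parameters are MSO-definable from the left-to-right order. They determine a canonical good tree. Order the children of each node from left to right.

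Starting from the root, give each point the least colour in $\{0,\dots,w\}$ not used by the outside neighbours of its subtree. Label each point by its colour, and by the colours of those of its left, right, lower and upper neighbours that are its ancestors. Such a neighbour is the nearest proper ancestor of that colour. So $\pi$ is MSO-definable in the labelled tree, on the same set of points.

A labelled plane tree encodes a member of $\mathcal C$ if and only if it decodes to a permutation that avoids $B$ and whose canonical labelled tree is the given one. This is an MSO property of the tree. ∎

*Proof of Theorem 1.2.* For $w=1,2,\dots$, test whether $\mathcal C$ has a member of tree-width exactly $w+1$. This is an MSO condition on the trees of Proposition 5.2, so it is decidable.

Deleting a point lowers tree-width by at most one, because $G_\pi-p$ is a subgraph of $G_{\pi\setminus p}$. A negative answer therefore shows that all members of $\mathcal C$ have tree-width at most $w$. By Theorem 1.1 a negative answer eventually occurs.

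Now take a deterministic bottom-up automaton for the language of Proposition 5.2, on the first-child/next-sibling encoding. Its transitions form an unambiguous context-free specification of $\mathcal C$. This gives a proper polynomial system for the generating function, which is thus algebraic. ∎

*Proof of Corollary 1.3.* Subclasses of a finitely based wqo class are finitely based and wqo, so Theorem 1.2 applies to them. Conversely, suppose that the class contains an infinite antichain. We may assume that its elements have distinct sizes. The classes obtained from its downward closure by deleting subsets of the antichain have uncountably many enumerations. Only countably many integer series are algebraic. ∎

## 6. Conclusion

The route from a basis to a specification, completed in [BBPR, BBPPR] for classes with finitely many simple permutations, extends to all finitely based wqo classes. By Corollary 1.3, no other finitely based class has only algebraic subclasses.

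We claim no useful bound on the running time. Making the algorithm efficient, in the way that [BBPR] did for the procedure of [BRV], is a natural next problem. Another is to adapt the proof to the graph conjecture of [LRZ].

## Appendix A. Zones of a thick path

Throughout the appendices, $\mathcal C$ satisfies the hypothesis of Theorem 4.4, and we assume for a contradiction that it contains thick paths of every length. Constants written $O(1)$ depend only on $k$.

**Definition A.1.** A *stage* consists of:

- a frame, and a connected graph $G$ of degree less than $k$ on its strips;
- a path $P$ in $G$, called the *spine*;
- a gridded set $\Pi$ that belongs to $\mathcal C$, has the edges of $G$ as its cells, and contains strands over $G$.

Every thick path is a stage. A *zone of a stage* is given by Lemma 4.2, with the strips of the stage as atoms, the horizontal atoms of $P$ as $W$, and the path $P$. We take $\rho$ large, and then $N$ much larger. This is possible when $P$ is long enough. In this appendix we fix such a zone, with graph $H$ and class $\mathcal D$.

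### A.1. Loops

A walk of $H$ is *admissible* if its chain belongs to $\mathcal D$. By Lemma 2.3(2), a walk is admissible as soon as its factors with at most $k$ edges are. By Lemma 2.3(3), every path is admissible. By hypothesis, admissible walks have bounded length.

It follows that $H$ has no cycle longer than $k$, since we could wind round it for ever. So the blocks of $H$ have diameter at most $k$ and size $O(1)$. We use two consequences freely:

- Along any path, cut vertices separating its two ends occur every $O(1)$ steps.
- The length of a path is within a constant factor of the distance between its ends.

A *side* with *base* $c$ is the union of a cut vertex $c$ and a component of $H-c$. A walk *enters* the side if it visits that component. A side is *looped* if it contains an admissible walk with more than $k$ edges that starts and ends at $c$ and does not otherwise visit $c$. Two sides *face each other* if they are disjoint or meet only in a common base.

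**Lemma A.2.** *No two looped sides face each other. Consequently some vertex $x$, the* focus*, belongs to every looped side.*

*Proof.* Suppose that two looped sides face each other, and join their bases by a path. Follow the first loop, the path, the second loop and the path backwards, and repeat. Every factor with at most $k$ edges is admissible by Lemma 2.3(3). So there are admissible walks of every length, a contradiction.

The second statement is the Helly property for subtrees of the block tree. ∎

This argument extends the construction in [Bri] of antichains from two non-monotone cells joined by a path.

### A.2. Kinks and ties

Consider a thick path in the content, each of whose strips lies inside a strip of the zone. It is *straight* if its strips lie in distinct strips of the zone, and their orientations all agree or all disagree with those of the zone. A *kink* is a subpath with at most $k$ edges that is not straight. A thick path without kinks is straight, because $H$ has no long cycle.

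An interval $Y$ of a strip $s$ is *$d$-tied* if the content has a directed path, using only strips within distance $d$ of $s$, from a point before $Y$ in $s$ to a point after $Y$ in $s$. A thick path is *$d$-tied at* one of its strips if that strip becomes $d$-tied when the parameters are restricted to a suitable interval.

**Lemma A.3.**
1. *If a thick path has a kink contained within $d$ steps of its strip $z$, then every compact interval of parameters of $z$ is $d$-tied.*
2. *Let a thick path be straight over $s_0\cdots s_m$ and $d$-tied at its first strip. If $s_i$ is a cut vertex at distance more than $d+k$ from $s_0$, then the side with base $s_i$ that contains $s_0$ is looped.*
3. *A straight thick path that is $d$-tied at both ends has length $O(d+1)$.*

*Proof.* (1) At a kink, a directed path can change its parameter arbitrarily. If two adjacent strips disagree in relative orientation, then in their cell one of them lowers the parameter and the other raises it. If two strips lie in the same strip of the zone, there are arcs from every point of the later one to every point of the earlier one. Combine this with Remark 2.4.

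(2) Restrict the parameters so that the first strip is tied. We may assume that parameters increase along the orientations of the zone. Move along the strands from $s_i$ to $s_0$ with small parameters, follow the tie, and move back to $s_i$ with large parameters.

Among the points just used, take a shortest directed path from the first to the last. Every arc between strand points lowers the parameter, so this path uses a point of the tie. It is therefore a chain with more than $k$ points. Only its first and last points meet $s_i$, so its walk is the required loop.

(3) Otherwise, applying (2) from both ends gives two looped sides that face each other. ∎

### A.3. Runs

A *run* is a subpath of the spine $P$ that lies within distance $\rho/2$ of the root and in the middle third of the layers. By (Z3), the ball of radius $\rho/2-1$ in $G$ around any atom of a run lies inside the strips of the zone.

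Suppose that a subpath of $P$ stays where (Z3) applies and crosses $m$ layers. Moving along its strands gives a directed path from its lowest layer to its highest. A shortest such path is a chain with at least $m-2$ points, so $m$ is bounded independently of $N$.

The ends of $P$ lie outside the strips. Therefore, from any atom of $P$ within $2k$ layers of layer $N/2$ and within distance $\rho/4$ of the root, a run extends in each direction until it is at distance $\lfloor\rho/2\rfloor$ from the root.

We say that $P$ *crosses* a cut vertex $c$ if it has an atom in $c$ whose two neighbours lie in different components of $H-c$. By Lemma 4.2 it then does so in every layer.

**Lemma A.4.** *If $P$ crosses a cut vertex $c$ within distance $\rho/4$ of the root, then $P$ is $k$-tied at some atom in $c$, within $2k$ layers of layer $N/2$.*

*Proof.* Let $I$ be the union of $k$ central layers of $c$. Let $U_i$ consist of the layers within $i$ of these, in the strips within distance $i$ of $c$. Thus $U_0=I$.

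Suppose that the strands of $P$ inside $U_k$ contain a directed cycle with at most $k$ points that uses an arc in $c$. Removing that arc leaves a path from an earlier to a later point of $c$, and this is the required tie. So assume that there is no such cycle.

Let $A$ be one of the two components involved in the crossing, and let $A'$ be the rest of $H-c$. Give a coordinate in $I$ the type $A$ or $A'$ according to the other strip of its point.

*Claim.* Take finitely many strand points of $P$, and shuffle their coordinates in $I$ arbitrarily, keeping the order within each type. The result belongs to $\mathcal C$.

It suffices to treat at most $k$ points. By (Z3), each point has exactly one coordinate in $U_i$ for at most one value of $i$. So for some $i\le k$, every point has both its coordinates in $U_i$ or neither. Consider the points inside $U_i$, after shuffling.

They contain no directed cycle that uses an arc in $c$. To see this, cut such a cycle at its arcs in $c$. Each remaining piece lies on one side of $c$, so it is unaffected by the shuffle. By our assumption, it does not end later in $c$ than it starts. But every arc in $c$ goes strictly earlier, so the cycle cannot close.

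Each strongly connected component therefore has at most one coordinate in $c$, and so is a pattern of the content. By (Z2), the sum of these components occurs inside $U_i$, with one component in each of some central layers. Together with the unchanged points outside $U_i$, this realizes the shuffled set in $\Pi$. The claim follows.

Now consider the atoms of $P$ in $I$ that have exactly one neighbour in $A$. Take three of them that are consecutive along $P$. Two of the three are traversed in the same direction. Take the subpath of $P$ between those two, and cut it at the third if the third lies between them.

The resulting one or two paths have equally many ends of type $A$ and of type $A'$. Merge the ends of the two types in an order-preserving way. This produces a cycle of strips with monotone cells. By Lemma 2.3(4) and the claim, every permutation with these monotone cells belongs to $\mathcal C$.

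After halving every strip if necessary, we can orient the cycle so that the two strips of each cell order it in the same way. The chains that wind round this cycle then belong to $\mathcal C$. They have unbounded length, a contradiction. ∎

## Appendix B. Passing to a coarser stage

A zone of a stage, together with a path $Q$ in its graph $H$, gives a new stage with spine $Q$. We keep only the content and prolong each strip at both ends. We then add strands over $H$, with parameters below $1/2$ before the content and parameters above $1/2$ after it.

The new set belongs to $\mathcal C$, because $\mathcal D$ is closed under sums. The part of a strip occupied by the old layers is called its *middle*.

**Lemma B.1.** *Let $Y$ be a $d$-tied interval in the middle of a strip $s$. Then $Y$ is also $d$-tied in any zone of the new stage whose strips contain the ball of radius $d$ around $s$.*

*Proof.* If all strips of the ball have the same orientation relative to the new zone, the same directed path works, possibly reversed. Otherwise the new strands have a kink within $d$ steps of $s$. By Lemma A.3(1), the whole middle of $s$ is then $d$-tied. ∎

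By Lemma A.3(1) and (3), there is a constant $K_1=O(1)$ such that, between any two kinks of a run, every $K_1$ consecutive edges contain a kink. Let $R$ be a large constant depending only on $k$, to be fixed in Appendix C. All zones will have $\rho\ge10R$.

**Definition B.2.** A *segment* from a vertex $v$ of $Q$ is a run of $P$, read in either direction, that starts in $v$ and ends in a vertex of $Q$ at distance at least $R$ from $v$. This last vertex is its *target*. We require:

- **(S)** if the run enters a looped side that avoids $v$ and has its base within distance $R/2$ of $v$, then that side contains the target.

The passage to the new stage is a *step* if every vertex $v$ of $Q$ at distance at least $2R$ from the ends of $Q$ has a segment.

The step is *kinked* if every such $v$ has two segments with the following properties. They leave the same atom in the two directions of $P$. Their targets lie on the two sides of $v$ along $Q$. Every $K_1$ consecutive edges of these segments contain a kink.

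**Proposition B.3.** *For every $L$ there is $L'$ with the following property. From any stage whose spine has length at least $L'$, one reaches a stage whose spine has length at least $L$, either by a kinked step or by a step followed by a kinked step.*

*Proof.* We obtain $Q$ by *loop erasure* of a walk formed by one or more runs. That is, we jump to the last visit of the current vertex, take one step, and repeat. Each vertex $v$ of $Q$ is thus assigned a time $\tau(v)$, after which the walk never visits an earlier vertex of $Q$. We shall always arrange that the first vertex $q_0$ of $Q$ is a vertex of $Q$ closest to the focus $x$.

*Criterion for segments.* Let $v$ be at distance at least $2R$ from $q_0$. Let $v'$ be a vertex of $Q$ at distance at least $R$ from $v$, such that $\tau(v)$ and $\tau(v')$ lie in the same run. We claim that the part of this run from $\tau(v)$ to $\tau(v')$ is a segment.

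Let $A$ be a looped side that avoids $v$ and has its base $c$ within distance $R/2$ of $v$. It contains $x$. It also contains $q_0$. Otherwise $d(x,q_0)\le d(x,v)$ would give $d(c,q_0)\le d(c,v)$, and hence $d(q_0,v)\le R$.

So $c$ lies on $Q$ before $v$. If $v'$ comes after $v$, the run does not visit $c$ after time $\tau(v)$. If $v'$ comes before $v$, it is too far from $v$ to lie between $c$ and $v$ on $Q$, and so $v'\in A$. In both cases (S) holds.

Now take a zone of very large radius.

*Case 1: some run has two kinks at distance at least $2L+2k$.* On the part of the run between them, take an atom closest to $x$. Follow the run from there to the farther kink, and erase loops. The resulting path $Q$ has length at least $L$. By the criterion, this is a kinked step.

*Case 2: there is no such run.* We construct $n$ runs, for a prescribed $n$. Start with a cut vertex $c_1$ near the root that is crossed by $P$. One exists, because a run leads from the root to distance $\lfloor\rho/2\rfloor$.

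Given a crossed cut vertex $c_i$, take the tied atom in it provided by Lemma A.4, and follow $P$ from there. By Lemma A.3(3), the first kink, if there is one, comes within $O(1)$ steps. All the kinks are therefore within distance $2L+O(1)$ of $c_i$. After them comes a straight *tail*, which is $O(1)$-tied at its first strip.

By Lemma A.3(2), after the first $O(1)$ steps of the tail, the side behind each of its separating cut vertices is looped, and so contains $x$. Choose such a cut vertex $a_i\ne x$ within $O(1)$ steps of the start of the tail. Then $a_i$ separates the rest of the tail from $x$. Up to $a_i$, the run stays within distance $D=2L+O(1)$ of $c_i$.

Choose two more separating cut vertices on the tail. The first, $a_i'$, is at distance between $2R$ and $2R+k$ beyond $a_i$. The second, $c_{i+1}$, is at distance between $D+1$ and $D+k+1$ beyond $a_i'$. End the $i$-th run at $c_{i+1}$, which $P$ crosses. For large $\rho$, all $n$ runs stay within distance $\rho/4$ of the root.

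All runs after the $i$-th stay strictly beyond $a_i'$. Let $Q$ be the loop erasure of the concatenated runs, from $a_1$ to $a_n'$. It contains the $i$-th tail from $a_i$ to $a_i'$, with times in the $i$-th run. These *tail pieces* occur along $Q$ with gaps of length $O(D)$.

If $\tau(v)$ lies in the $i$-th run, one of $a_i$ and $a_i'$ is at distance at least $R$ from $v$. By the criterion, we have a step.

It remains to show that Case 1 holds for the new stage. Take $n$ so large that this stage has a zone whose radius is much larger than $D$. By Lemma A.4, $Q$ is tied at some atom $z$ of this second zone. Follow a run of $Q$ backwards from $z$, as far as it extends.

We claim that its straight subpaths have length $O(D)$. Suppose that one is longer. Extend it forwards until it reaches a kink or $z$, so that it is $O(1)$-tied at its forward end. It contains a whole tail piece, well before that end.

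The corresponding tail of $P$ is straight over this piece in the second zone. Going backwards along the tail, we reach a kink or the start of the tail. By Lemma A.3(1) or Lemma B.1, the tail is $O(1)$-tied there. Lemma A.3(2) now gives a looped side behind a cut vertex of the tail piece. Applied from the forward end, it gives a looped side ahead of a later cut vertex. These sides face each other, contradicting Lemma A.2.

The run therefore has kinks within $O(D)$ steps of both its ends. Its ends are very far apart, so Case 1 applies. ∎

## Appendix C. Proof of Theorem 4.4

We use constants $K\ll K'\ll r\ll R$, all depending only on $k$. Each is chosen large enough in terms of the previous ones.

### C.1. Towers

By Proposition B.3 there are arbitrarily long sequences of stages, joined by steps, in which every step that is not kinked lies between two kinked steps. Number the stages $0,1,2,\dots$ from the coarsest to the finest. Write $H_j$ and $Q_j$ for the graph and spine of stage $j$. Ties and looped sides *at stage $j$* refer to the zone from which that stage was built.

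Let $v_0$ be a vertex of $Q_0$ far from its ends. Given $v_j$, choose a segment from it, with target $t_j$, and let $v_{j+1}$ be its first atom. If the step to stage $j$ is kinked and $j\ge1$, choose the direction so that $t_j$ lies on the side of $v_j$ taken by the previously chosen segment.

Let $B_j$ be the ball of radius $R$ around $v_j$ in $H_j$. The atom $v_{j+1}$ belongs to a run. So it is far from the ends of $Q_{j+1}$, and inclusion of strips gives a graph homomorphism $B_{j+1}\to B_j$.

The balls have bounded size. By König's lemma there is an infinite sequence of balls, with their orientations and maps, every initial part of which comes from such a tower.

A *thread* is a sequence of strips $u_j\in B_j$ with $u_{j+1}\subseteq u_j$ for all $j$. There are $O(1)$ threads, and $(v_j)$ is one of them. A strip is *central* if it belongs to a thread, and a path is central if all its strips are. The *type* of a central path is its sequence of threads, together with the orientations of its strips.

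Choose $j_0$ so that distinct threads have distinct strips from stage $j_0$ on, and every type occurring from stage $j_0$ on occurs infinitely often. Choose $j_0<j_1<\dots<j_M$ so that each $B_{j_{a+1}}$ maps into the central strips of $B_{j_a}$. This is possible because the balls are finite. The number $M$ is specified below.

Finally, take an actual tower that realizes these stages, and is long enough for each such type to occur twice more after stage $j_M$. This gives the following property.

- **(R)** For $j_0\le j\le j_M$, every central path of stage $j$ is followed, through the same threads, by the strands of two different stages beyond $j_M$. These strands are straight at stage $j$.

### C.2. The spine is not central

**Lemma C.1.** *Let $j_0+2\le j\le j_M$. No central path leads from $v_j$ to a cut vertex that separates $v_j$ from $t_j$ and is at distance at least $K'$ from $v_j$.*

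*Proof.* First suppose that the step from stage $j$ to stage $j-1$ is kinked. In this case we prove the statement with $K$ in place of $K'$, and for all $j>j_0$.

If it fails, a central path reaches such a cut vertex $z$ at distance between $K$ and $K+k$. Both $v_j$ and $z$ lie on $Q_j$, within $K_1$ steps of kinks. So their middles are $O(1)$-tied at stage $j-1$.

The central path maps injectively to stage $j-1$. By (R), it is followed by a straight thick path whose end strips lie in these two middles. For large $K$, this contradicts Lemma A.3(3).

Now suppose that the step is not kinked. The step to stage $j-2$ is then kinked, so the statement with $K$ holds at stage $j-1$. Let a central path reach a cut vertex $z$ as in the lemma, at distance at most $K'+k$. By our choice of directions, $z$ lies on the segment chosen from $v_{j-1}$.

The image of the central path leads from $v_{j-1}$ to the strip $\bar z$ containing $z$. Let $c$ be a separating cut vertex on it at distance between $K$ and $K+k$ from $v_{j-1}$. Let $A$ be the side with base $c$ that contains $\bar z$. This side does not contain $t_{j-1}$. By (S), neither $A$ nor any smaller side near $\bar z$ entered by the segment is looped.

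Let $K_2=O(1)$ be large, with $K_2\ll K'$. If the segment has a kink within $K_2$ steps of $z$, then the middle of $z$ is $O(1)$-tied. By (R) and Lemma A.3(2), applied to the central path from $\bar z$ back to $c$, the side $A$ is looped. This is a contradiction.

Otherwise the segment is straight for $K_2$ steps on each side of $z$. One of these two halves leads away from $c$, into a smaller side $A'\subset A$ with base near $\bar z$. Both ends of the segment lie outside $A$, so continuing in that direction we meet a kink. Apply Lemma A.3(2) to the straight part from the first such kink back to $z$. It shows that $A'$ is looped, again a contradiction. ∎

### C.3. Tubes

For each thread, choose a coordinate $\xi$ in the middle of its strip at the finest stage. Let $\Sigma$ consist of the strand points of stage $j+1$ whose two coordinates lie in strips of $B_j$, for all $j$ with $j_1\le j<j_M$. These points survive to stage $0$, so $\Sigma$ belongs to $\mathcal C$. Their coordinates lie in central strips of stage $j_0$.

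Cut each central strip of stage $j_0$ at its coordinate $\xi$, and orient the two halves away from $\xi$. This gives a frame with $O(1)$ strips. Let $\ell\ge3$ bound the length of the chains of $\mathcal C$ in all frames of that size, and take $M=2\ell+6$.

The *depth* of a coordinate is the largest $a\le M$ for which it lies in a central strip of stage $j_a$. Consider a point of $\Sigma$ from stage $j+1$, where $j_a\le j<j_{a+1}$. Both its coordinates have depth at least $a-1$, by the choice of the $j_a$. They have depth at most $a+1$, because strand points avoid the middles of their strips. Consequently, each arc in our frame lowers the smaller depth of a point by at most $2$.

Let $Z$ be the set of points of $\Sigma$ reachable from a point with a coordinate of depth $M$. Shortest paths have at most $\ell$ points, so all coordinates in $Z$ have depth at least $4$.

For each thread, define its *tube* as the smallest interval containing its strip of stage $j_M$ and all coordinates of $Z$ in its strip of stage $j_0$. Since $Z$ is closed under $\to$, we have:

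- **(T)** every point of $\Sigma$ has both its coordinates in tubes or neither.

Call a strip of a stage *inside* if the tubes contain a nontrivial interval of its parameters, and *outside* otherwise. By (T), two strips joined by strands of $\Sigma$ are both inside or both outside.

The strip $v_{j_M}$ is inside and $v_{j_2}$ is outside. Choose $j$, with $j_2\le j<j_M$, such that $v_j$ is outside and $v_{j+1}$ is inside. Then all strips of $B_j$ are outside.

It follows that tubes meet the middle of a strip of $B_j$ only if that strip is central. Indeed, a tube reaching the middle of a non-central strip would contain half of its parameters.

### C.4. The contradiction

From now on, arcs and ties refer to stage $j$. Let $H^\circ$ be the union of the blocks of $H_j$ that meet the ball of radius $r$ around $v_j$. A walk that leaves $H^\circ$ enters a side, and can return only through the base of that side.

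Follow the segment from $v_j$. Its first atom $v_{j+1}$ is inside. As long as its atoms in $H^\circ$ are inside, they cover a connected set of central strips. By Lemma C.1, this cannot last until the segment leaves $H^\circ$ for the last time.

So there is a first atom in $H^\circ$ that is outside. By (T), it ends an excursion into a side $A$, with base $c$, and the first atom of that excursion is inside. Moreover, a central path joins $v_j$ to $c$.

Take a separating cut vertex $c'$ on this path, at distance between $K'$ and $K'+k$ from $v_j$. Let $A'\supset A$ be the side with base $c'$ that contains $c$. By Lemma C.1, neither $A$ nor $A'$ contains the target. By (S), neither is looped.

Suppose that the last atom of the excursion lies after the tube in $c$. The other case is symmetric, by reversing all orientations. Moving along the strands of the excursion gives a directed path from a point in the tube of $c$ to a point $q$ after that tube.

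Take a shortest such path among these strand points. Its walk stays in $A$. Since $A$ is not looped, each part between consecutive visits to $c$ has at most $k$ edges. So the path stays within distance $k$ of $c$, and its points belong to $\Sigma$.

Let $p$ be the first point of this path that is not in the tubes. By (T), $p$ lies before the tube in some central strip $s$. The earlier points of the path are in the tubes, so they give a central path from $c$ to $s$ within distance $k$ of $c$.

By (R), the strands of some stage $j'>j_M$ follow this central path, and they lie in the tubes. We choose $j'$ to be the first such stage. Start in $c$, before the middle of the strip of stage $j'$, and move along these strands to $s$. Then take an arc to $p$, and continue to $q$. This shows that the middle of that strip of stage $j'$ is $O(1)$-tied.

Now consider the central path from $c$ back to $v_j$. When choosing the tower, we may take it long enough that every type also recurs after all these first occurrences. So the strands of a stage finer than $j'$ follow this path and are straight. Their first strip lies in the middle that we have just tied.

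Since $r\gg K'$, Lemma A.3(2) shows that $A'$ is looped. This contradiction proves Theorem 4.4. ∎
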